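# The orbit method for quantum groups and quantum symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected complex semisimple group and $\mathcal O_q(G)$ its Drinfeld–Jimbo quantized function algebra, with $q$ not a root of unity. The primitive ideals of $\mathcal O_q(G)$ are known to be in bijection with the symplectic leaves of $G$. A conjecture going back to Hodges and Levasseur predicts that the two spaces are homeomorphic.

We prove this conjecture for every $G$, together with its analogue for prime ideals. We obtain the same result for all quantum Schubert cells, including quantum matrices, and, for transcendental $q$, for the quantization of every symmetric space $G/K$. The proof rests on a stronger fact. When the classical and quantum function algebras of a Schubert cell are identified by the dual canonical basis, the Poisson prime ideals of the first and the prime ideals of the second are the same linear subspaces.

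## §0 Introduction

A basic question about a quantization is how much of the classical object it leaves unchanged. Drinfeld [Dr] showed that the Drinfeld–Jimbo deformation comes from a twist, and Donin and Shnider [DS1] constructed the twist by cohomological methods. In their presentation the quantized function algebra has the classical coalgebra structure, and only the product is deformed. Among their intended applications were the symmetric spaces $G/K$, whose $r$-matrix bracket they quantized in [DS2]. The group itself is the symmetric space $(G\times G)/G$. We show that, although the product is deformed, the space of prime ideals is not.

We recall the terminology. The set $\operatorname{Spec}A$ of prime ideals of an algebra has the Zariski topology, in which a closed set consists of the primes containing a given subset of $A$. The annihilators of simple modules form a subspace $\operatorname{Prim}A$. For a Poisson algebra we consider the prime ideals which are Poisson ideals. The set of symplectic leaves of a Poisson variety has the quotient of the Zariski topology.

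Hodges and Levasseur [HL] proposed an orbit method for $\mathcal O_q(G)$. The primitive ideals were classified by Joseph [J] and by Hodges, Levasseur and Toro [HLT], and Yakimov [Y2] gave an equivariant bijection with the leaves. These results describe the spectrum as a finite union of strata, but do not determine how the strata are glued. The conjecture that there is a *homeomorphism* is formulated in [G2, Y2], and the gluing problem is studied in [BG2]. To our knowledge the only simple groups for which it had been proved are $SL_2$ [G2] and $SL_3$ [F]. The analogous statements are known for quantum affine spaces [GL] and for the $C^*$-algebras of the compact forms [NT]. For general quantum symmetric spaces we know of no earlier classification of the prime ideals.

Our main result, Theorem 4.1, gives torus-equivariant homeomorphisms

$$\{\text{Poisson primes of }\mathcal O(G/K)\}\cong\operatorname{Spec}\mathcal O_q(G/K),\qquad \{\text{leaves of }G/K\}\cong\operatorname{Prim}\mathcal O_q(G/K).$$

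It applies to $\mathcal O_q(G)$ for every $q$ which is not a root of unity, and to all symmetric spaces for transcendental $q$.

Instead of computing inclusions between primes, we find a linear identification under which the ideals coincide. Goodearl and Letzter [GL] used this device for quantum affine spaces, with symmetrically normalized monomials. We use the dual canonical basis. Its behaviour under multiplication by quantum minors is known from work of Kimura [Ki] and Kimura and Oya [KO]; see [KKOP] for a categorical version. We need to extend this property to all the elements which occur in the centres of the strata.

In §1 we collect the facts about canonical bases, and in §2 we study normal elements. In §3 we prove the theorem for Schubert cells extended by a torus. In §4 we show that the whole spectrum of a quantum symmetric space is visible on its open Borel orbit, which is such an extended cell. An induction needed in §2 is carried out in the appendix.

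## §1 Preliminary remarks on canonical bases

Fix opposite Borel subgroups $B,B^-$ of $G$ with common torus $T$. Let $W,P,P^+,Q$ denote the Weyl group, the weights, the dominant weights and the root lattice, and let $\alpha_i$ be the simple roots. Short roots have $(\alpha,\alpha)=2$. The algebra $U=U_q(\mathfrak g)=U^-U^0U^+$ has comultiplication

$$\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad \Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i.\tag1$$

Let $V(\lambda)$ be the simple module of highest weight $\lambda\in P^+$. The algebra $\mathcal O_q(G)$ is spanned by the matrix coefficients $c_{\xi,v}(u)=\langle\xi,uv\rangle$ of these modules, with $c_{\xi,v}c_{\eta,v'}=c_{\xi\otimes\eta,v\otimes v'}$. We write $v_{w\lambda}$ for the canonical basis vector of extremal weight $w\lambda$, and $\xi_{w\lambda}$ for the dual basis vector.

Put $q=t^2$. The canonical bases and their duals span forms over $\mathbb Z[t^{\pm1}]$, which we call *generic*. A *specialization* sends $t$ either to a nonzero complex number which is not a root of unity, or to $1$. At $t=1$ the function algebras are commutative, with bracket $(fg-gf)/(q-1)$. On $G$ this is a multiple of the Sklyanin bracket of

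$$r=\sum_{\alpha>0}e_\alpha\wedge f_\alpha,\qquad (e_\alpha,f_\alpha)=1.$$

We treat all specializations together by the following convention. **At $t=1$, "ideal" means Poisson ideal, "centre" means Poisson centre, and a relation $uf=q^afu$ means $\{u,f\}=a\,uf$.** We write $f\sim g$ if $f$ is a nonzero scalar multiple of $g$.

Let $\mathcal A$ be the graded dual of $U^+$, and let $|f|\in Q$ denote the degree of a homogeneous element. Extend $f\in\mathcal A$ to $U^+U^0$ by the counit of $U^0$, and let $e^\gamma$ be the character of $U^+U^0$ of weight $\gamma$. The image of $\mathcal O_q(G)$ under restriction to $U^+U^0$ is $\mathcal O_q(B)=\bigoplus_{\gamma\in P}\mathcal Ae^\gamma$. Here $\mathcal A$ is a subalgebra, and

$$e^\gamma f=q^{(\gamma,|f|)}fe^\gamma,\qquad c_{\xi,v}|_B=D_{\xi,v}\,e^\mu,\tag2$$

where $v$ has weight $\mu$ and $D_{\xi,v}$ is the restriction of $c_{\xi,v}$ to $U^+$.

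Let $\mathbf B$ be the dual canonical basis of $\mathcal A$, with each element of degree $\beta$ multiplied by $t^{(\beta,\beta)/2}$. We use three known facts about it.

**(C1)** [Lu1, 1.2] The additive map $*$ with $(t^kb)^*=t^{-k}b$ for $b\in\mathbf B$ is an antiautomorphism of the generic algebra $\mathcal A$.

**(C2)** [K, §8.2] Each map $U^\pm\to V(\lambda)$, $u\mapsto uv_{w\lambda}$, sends canonical basis elements to canonical basis elements or to zero. The nonzero images are distinct.

The *quantum Schubert cell* $\mathcal A(w)$ is the subalgebra of $\mathcal A$ spanned by all $D_{\xi,v_{w\lambda}}$. By (C2) it is spanned by a subset of $\mathbf B$. The standard pairing identifies it with the algebra generated by the root vectors of a reduced word for $w$; see [Y1, Ki].

Suppose $s_iw<w$. The operator $(\partial f)(u)=f(E_iu)$ preserves $\mathcal A(w)$, and by (1)

$$\partial(fg)=\partial f\cdot g+q^{(\alpha_i,|f|)}f\cdot\partial g.\tag3$$

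Let $\mathcal A'$ be its kernel in $\mathcal A(w)$, and let $x\in\mathcal A(w)$ be the basis element of degree $\alpha_i$. Then (3) gives

$$fx-q^{(\alpha_i,|f|)}xf\in\mathcal A'\quad\text{for homogeneous }f\in\mathcal A'.\tag4$$

**(C3)** [Lu1, Ch. 38; Lu2; Ki, §§3–4] The algebra $\mathcal A'$ is spanned by a subset $\mathbf B'$ of $\mathbf B$. A braid group operator gives an isomorphism $\mathcal A(s_iw)\to\mathcal A'$ which preserves the bases and acts on degrees by $s_i$. The elements $[x^nb]=t^{n(\alpha_i,|b|)}x^nb$, with $b\in\mathbf B'$ and $n\ge0$, form a basis of $\mathcal A(w)$. The set $\mathbf B\cap\mathcal A(w)$ consists of the unique $*$-invariant elements of the sets

$$[x^nb]+\sum_{k<n,\ b'\in\mathbf B'}t^{-1}\mathbb Z[t^{-1}]\,[x^kb'].\tag5$$

In particular, every specialization of $\mathcal A(w)$ is an iterated Ore extension, hence noetherian. The operator $\partial$ lowers any positive degree in $x$ by exactly one.

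## §2 Construction of the normal elements

Let $R=\bigoplus_{\lambda\in P^+}V(\lambda)^*$, with product dual to the embeddings $V(\lambda+\mu)\to V(\lambda)\otimes V(\mu)$. These embeddings send $v_{y(\lambda+\mu)}$ to $v_{y\lambda}\otimes v_{y\mu}$ for every $y\in W$. Hence

$$R\longrightarrow\mathcal O_q(B),\qquad \xi\longmapsto D_{\xi,v_{w\lambda}}e^{w\lambda}\quad(\xi\in V(\lambda)^*)\tag6$$

is a homomorphism. For the same reason $I^y=\bigoplus_\lambda(U^-v_{y\lambda})^\perp$ is an ideal of $R$.

For $y\le w$, let $J_y$ be the span of the $D_{\xi,v_{w\lambda}}$ with $\xi\in I^y$. It is an ideal of $\mathcal A(w)$, and by (C2) it is spanned by a subset of $\mathbf B$ which does not depend on the specialization. We quote the following classification.

**Theorem 2.1** (Gorelik, Yakimov, Goodearl–Yakimov [Go, Y1, Y3, GY]). *In every specialization the graded prime ideals of $\mathcal A(w)$ are the $J_y$, $y\le w$, and the quotients are domains.*

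*At $t=1$, $\mathcal A(w)$ is the coordinate ring of $BwB/B$, and $J_y$ is the ideal of the closure of $R_{y,w}=B^-yB/B\cap BwB/B$. These varieties are smooth and irreducible of dimension $\ell(w)-\ell(y)$. They are the $T$-orbits of symplectic leaves.*

The references treat simple groups; the semisimple case follows by taking tensor products.

Fix $y\le w$. Put $\bar{\mathcal A}=\mathcal A(w)/J_y$, with its induced basis $\bar{\mathbf B}$. Call $m\in\bar{\mathbf B}$ *frozen* if $m\bar{\mathbf B}\subset t^{\mathbb Z}\bar{\mathbf B}$ in the generic algebra. Applying $*$, we see that for each $b\in\bar{\mathbf B}$ there are $k\in\mathbb Z$ and $m\odot b\in\bar{\mathbf B}$ with

$$mb=t^k\,m\odot b,\qquad bm=t^{-k}\,m\odot b.\tag7$$

The map $b\mapsto m\odot b$ is injective, because $\bar{\mathcal A}$ is a domain. This gives a *cancellation rule*: if $m$ is frozen and $mf$ is a multiple of a basis element, then so is $f$. Consequently, if $m$ and $m\odot m'$ are frozen, then so is $m'$.

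Call a nonzero homogeneous element $u$ *log-central with exponent* $\nu\in P$ if $uf=q^{(\nu,|f|)}fu$ for all homogeneous $f$.

Let $d_{y,\lambda}$ be the basis element proportional to the minor $D_{\xi_{y\lambda},v_{w\lambda}}$. Its degree is $y\lambda-w\lambda$. At $t=1$ it vanishes nowhere on $R_{y,w}$, so it does not belong to $J_y$.

**Lemma 2.1.** *The element $d_{y,\lambda}$ is frozen, and it is log-central with exponent $-(y\lambda+w\lambda)$.*

**Proof.** Let $\eta\in V(\kappa)^*$ be supported on the weight $\mu$, and let $u\in U^-$. By (1),

$$\langle\xi_{y\lambda}\eta,uv_{y(\lambda+\kappa)}\rangle=\langle\eta,uv_{y\kappa}\rangle,\qquad
\langle\eta\xi_{y\lambda},uv_{y(\lambda+\kappa)}\rangle=q^{(\mu-y\kappa,\,y\lambda)}\langle\eta,uv_{y\kappa}\rangle.\tag8$$

Suppose $\eta$ is a dual canonical basis vector outside $I^y$. The first equation and (C2) show that $\xi_{y\lambda}\eta$ is congruent modulo $I^y$ to a dual canonical basis vector. Applying (6), we find that $d_{y,\lambda}b$ lies in $t^{\mathbb Z}\bar{\mathbf B}\cup\{0\}$ for every $b\in\bar{\mathbf B}$. It is nonzero since $\bar{\mathcal A}$ is a domain.

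Equations (8) also give $\eta\xi_{y\lambda}\equiv q^{(\mu-y\kappa,y\lambda)}\xi_{y\lambda}\eta$ modulo $I^y$. The element $b=D_{\eta,v_{w\kappa}}$ has degree $\mu-w\kappa$, so (2) and (6) turn this congruence into $b\,d_{y,\lambda}=q^{(y\lambda+w\lambda,|b|)}d_{y,\lambda}\,b$. ∎

Let $\mathcal A_y$ be the localization of $\bar{\mathcal A}$ at all the $d_{y,\lambda}$. It has a basis $\mathbf B_y\supset\bar{\mathbf B}$ consisting of the $*$-invariant elements of the form $t^kd_{y,\lambda}^{-1}b$. Formula (7) holds on $\mathbf B_y$ whenever $m\in\mathbf B_y$ is a frozen element divided by a minor. Since $d_{y,\lambda}\odot d_{y,\mu}=d_{y,\lambda+\mu}$, we can define $d_{y,\lambda}\in\mathbf B_y$ for all $\lambda\in P$.

**Lemma 2.2.** *In every specialization $\mathcal A_y$ has no nonzero proper graded ideals. If $u\in\mathcal A_y$ is log-central of degree $\beta$ and exponent $\nu$, then there is $\lambda_0\in P$ with*

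$$y\lambda_0=\beta-\nu,\qquad w\lambda_0=-\beta-\nu,\qquad u^2\sim d_{y,\lambda_0}.\tag9$$

**Proof.** A maximal graded ideal contracts to a graded prime $J_{y'}\supset J_y$ containing no $d_{y,\lambda}$. These conditions concern only subsets of the basis, so they may be read at $t=1$. There $d_{y,\rho}$ vanishes on the boundary of $R_{y,w}$, which forces $y'=y$.

It follows that the central elements of degree zero form a field. This field has countable dimension over $\mathbb C$, so it equals $\mathbb C$.

Commuting $u$ with $d_{y,\lambda}$ in the two possible ways gives $(\nu,y\lambda-w\lambda)=(\beta,y\lambda+w\lambda)$ for all $\lambda$. Thus $y^{-1}(\beta-\nu)=-w^{-1}(\beta+\nu)$. Call this weight $\lambda_0$. Then $d_{y,\lambda_0}$ has degree $2\beta$ and exponent $2\nu$, so $u^2d_{y,\lambda_0}^{-1}$ is central of degree zero. ∎

The lemma controls only the square of $u$. The next proposition, proved in the appendix, controls $u$ itself.

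**Proposition 2.1.** *In every specialization, each log-central element of $\bar{\mathcal A}$ is a scalar multiple of a frozen element.*

## §3 Construction of the orbit map

For $w\in W$ and a subgroup $\Gamma\subset P$, put

$$\mathcal N=\mathcal N(w,\Gamma)=\bigoplus_{\gamma\in\Gamma}\mathcal A(w)e^\gamma\subset\mathcal O_q(B).$$

This algebra is graded by $Q\times\Gamma$. The torus $T$ acts by left translations, with weight $\beta+\gamma$ in degree $(\beta,\gamma)$.

Extend $*$ by fixing each $e^\gamma$. The elements $t^{(\gamma,|b|)}be^\gamma$, with $b\in\mathbf B\cap\mathcal A(w)$, form a $*$-invariant basis. Let $\mathcal N_1$ be the specialization at $t=1$ and $\mathcal N_q$ any other specialization. Let $\Psi:\mathcal N_1\to\mathcal N_q$ be the linear isomorphism which preserves this basis.

**Theorem 3.1.** *The map $\mathfrak p\mapsto\Psi(\mathfrak p)$ is a bijection from the Poisson prime ideals of $\mathcal N_1$ onto the prime ideals of $\mathcal N_q$. It is a $T$-equivariant homeomorphism.*

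**Proof.** Work in any specialization. The largest graded ideal contained in a prime $\mathfrak p$ is prime. Since the $e^\gamma$ are units, Theorem 2.1 shows that this ideal is $J_y\mathcal N$ for some $y\le w$. The $d_{y,\lambda}$ are normal modulo $J_y\mathcal N$ and do not lie in $\mathfrak p$. Hence the primes of $\mathcal N$ are exactly the inverse images of the primes of the algebras

$$\mathcal N_y=\bigoplus_{\gamma\in\Gamma}\mathcal A_ye^\gamma,\qquad y\le w.$$

Give $\mathcal N_y$ the $*$-invariant basis obtained from $\mathbf B_y$. The map $\mathcal N\to\mathcal N_y$ sends basis elements to basis elements or zero, independently of the specialization.

By Lemma 2.2, $\mathcal N_y$ is graded simple. For a graded simple algebra, extension and contraction are inverse bijections between the ideals of its centre and its own ideals, and they preserve primes. See [BG1, II.3], and [G1, §§3–4] for the Poisson case. Thus the primes of $\mathcal N_y$ are the subspaces $\mathfrak q\mathcal N_y$, where $\mathfrak q$ is a prime of the centre $Z_y$.

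The centre is spanned by homogeneous elements $ue^\gamma$, and for such an element $u$ is log-central with exponent $-\gamma$. Clear the denominator of $u$ and apply Proposition 2.1. It follows that $Z_y$ is spanned by basis elements $z$ which satisfy, in the generic algebra,

$$zb=t^{k(b)}z\odot b,\qquad bz=t^{-k(b)}z\odot b$$

for every basis element $b$ of $\mathcal N_y$.

Such a $z$ is central in a given specialization if and only if all $k(b)$ vanish. For $t\ne1$ this holds because $q$ is not a root of unity. For $t=1$ it holds because $\{z,b\}=k(b)\,z\odot b$.

Therefore $Z_y$ is spanned by the same basis elements in all specializations, and they act by $zb=z\odot b$, a formula in which $t$ does not occur. The algebra $Z_y$, its primes $\mathfrak q$, the subspaces $\mathfrak q\mathcal N_y$ and their inverse images in $\mathcal N$ are thus independent of the specialization. This proves the first statement.

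A prime $\mathfrak p$ contains a subset $S$ if and only if $\Psi(\mathfrak p)$ contains $\Psi(S)$, so the bijection is a homeomorphism. It is equivariant since $\Psi$ preserves the grading. ∎

**Proposition 3.1.** *The $T$-stable primes of $\mathcal N$ are the $J_y\mathcal N$, and $T$ acts transitively on the maximal ideals of each $Z_y$. The primes defined by these maximal ideals are the primitive ideals of $\mathcal N_q$. In $\mathcal N_1$ they are the vanishing ideals of the symplectic leaves, and distinct leaves have distinct ideals.*

**Proof.** Suppose a central element of degree $(\beta,\gamma)$ has $T$-weight zero. Then (9), with $\nu=-\gamma$, gives $\lambda_0=0$, and so $\beta=\gamma=0$. Hence $Z_y$ is a Laurent polynomial ring whose monomials have distinct $T$-weights. This proves the first sentence.

We use the following theorem of Goodearl and Letzter [BG1, II.8.4]. In a noetherian complex algebra of countable dimension, with a rational torus action having finitely many stable primes, the primitive ideals are the primes which are maximal in their strata. This gives the second sentence.

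Now let $t=1$. Let $H$ be the torus with character lattice $Q\times\Gamma$, and let $S_y$ be the smooth variety with coordinate ring $\mathcal N_y$. By the last assertion of Theorem 2.1, the Hamiltonian vector fields and $\operatorname{Lie}H$ together span every tangent space of $S_y$.

The Hamiltonian fields of the functions $\log d_{y,\lambda}$ and $\log e^{\gamma'}$ come from a rational subspace $\mathfrak h_0\subset\operatorname{Lie}H$. A character $(\beta,\gamma)$ vanishes on $\mathfrak h_0$ exactly when

$$\beta\perp\Gamma,\qquad y^{-1}(\beta+\gamma)=w^{-1}(\gamma-\beta).$$

If $\lambda_0$ denotes this common weight, then $d_{y,\lambda_0}e^{2\gamma}$ is central of degree $(2\beta,2\gamma)$. Thus the leaves in $S_y$ have codimension at most $\dim H-\dim\mathfrak h_0\le\dim Z_y$.

The fibres of $S_y\to\operatorname{Max}Z_y$ are permuted transitively by $T$, so they are smooth of codimension $\dim Z_y$. They are irreducible because their ideals are prime. Each is a union of leaves which are open in it, and is therefore a single leaf. ∎

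Taking $\Gamma=0$ gives the following result. Quantum matrices are the Schubert cell algebras of the open cells in Grassmannians.

**Corollary 3.1.** *Let $q$ not be a root of unity. The primitive spectrum of any quantum Schubert cell, in particular of quantum $m\times n$ matrices, is homeomorphic to the space of symplectic leaves of its classical limit. Its prime spectrum is homeomorphic to the space of Poisson primes.*

## §4 The Drinfeld–Jimbo quantum group and quantum symmetric spaces

Let $\theta$ be an involution of $G$, with $K=G^\theta$ and $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Choose $T$ and $B$ in the position used to define the Satake diagram. Thus $T$ is $\theta$-stable, $\theta$ is the identity on the semisimple subalgebra belonging to a set $X$ of simple roots, and $\theta$ sends all other positive roots to negative roots. Put

$$\Gamma=(1-\theta)P,\qquad\Gamma^+=\Gamma\cap P^+,\qquad w=w_Xw_0,$$

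where $w_X$ and $w_0$ are the longest elements of $W_X$ and $W$. The lattice $\Gamma$ is orthogonal to $X$. It contains $\rho-\theta\rho$, which is positive on the other simple coroots. In particular $\Gamma^+$ generates $\Gamma$.

If $r_X$ is the part of $r$ belonging to $X$, then $r_X\in\wedge^2\mathfrak k$, and $\theta$ changes the sign of $r-r_X$. Hence $r\in\mathfrak k\wedge\mathfrak g$. It follows that $\mathcal O(G/K)$ is a Poisson subalgebra of $\mathcal O(G)$, with bracket given by the action of $r$ on $G/K$. This is the $r$-matrix bracket of [DS2].

By a *quantization of $K$* we mean a subalgebra $\mathcal K\subset U$ which contains $E_j,F_j,K_j^{\pm1}$ for $j\in X$, satisfies $\Delta\mathcal K\subset U\otimes\mathcal K$, and has the following properties.

**(K1)** Every $V(\lambda)$ is a semisimple $\mathcal K$-module.

**(K2)** The space of $\mathcal K$-invariants in $V(\lambda)$ is a line $\mathbb Cs_\lambda$ for $\lambda\in\Gamma^+$, and is zero otherwise.

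**(K3)** All weights of $s_\lambda$ lie in $\Gamma$, and its components of weights $\lambda$ and $w_0\lambda$ are nonzero.

The quantum symmetric space is the subalgebra $A=\mathcal O_q(G/K)$ of $\mathcal O_q(G)$ spanned by the $c_{\xi,s_\lambda}$. At $t=1$ we put $A=\mathcal O(G/K)$. Properties (K2) and (K3) then hold by the Cartan–Helgason theorem and the density of $BK$ and $B^-K$.

**Example 4.1.** Let $\omega$ be the Cartan involution of $U$, which exchanges $E_i$ and $F_i$ and reverses the comultiplication. For the group $G\times G$ take

$$\mathcal K=(1\otimes\omega)\Delta(U)\subset U\otimes U.$$

Here $X$ is empty and $\Gamma=\{(\mu,\mu):\mu\in P\}$. Properties (K1)–(K3) hold for every $q$ which is not a root of unity, by complete reducibility and Schur's lemma. If $S$ is the antipode, then $a\otimes b\mapsto a\,S(\omega b)$ is a coalgebra map. Its transpose is an algebra isomorphism $\mathcal O_q(G)\to A$, and a Poisson isomorphism at $t=1$.

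**Example 4.2.** For any $\theta$, Letzter's standard coideal subalgebra is generated by the $E_j,F_j$ with $j\in X$, the $K_\beta$ with $\theta\beta=\beta$, and elements $F_iK_i+Z_i$ for $i\notin X$. Here $Z_i$ has the positive weight $-\theta\alpha_i$. For transcendental $q$, properties (K1) and (K2), and the nonvanishing of the highest component of $s_\lambda$, are results of Letzter [Le1, §7; Le2, §3].

The rest of (K3) follows from the form of the generators. They are homogeneous modulo $\Gamma$, so all weights of $s_\lambda$ lie in $\lambda+\Gamma=\Gamma$. A component of $s_\lambda$ of least height is killed by every $F_i$, so it is a lowest weight vector.

Normalize $s_\lambda$ to have lowest component $v_{w_0\lambda}$, and put $f_\lambda=c_{\xi_{w_0\lambda},s_\lambda}$. By (K3), $w_0\Gamma^+=-\Gamma^+$. The next lemma describes the open $B$-orbit in $G/K$ and its quantization.

**Lemma 4.1.** *Restriction to $B$ embeds $A$ in $\mathcal N=\mathcal N(w,\Gamma)$ and sends $f_\lambda$ to $e^{w_0\lambda}$. The algebra $\mathcal N$ is the left and right Ore localization of $A$ at the elements $f_\lambda$.*

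**Proof.** We first check that

$$\mathcal A(w)=\{f\in\mathcal A:\ f(U^+E_j)=0\text{ for all }j\in X\}.\tag{10}$$

One inclusion holds because $E_jv_{w\lambda}=0$. For the other, recall that the annihilator of $v_{w_0\lambda}$ in $U^+$ is the left ideal generated by the $E_i^{1-\langle w_0\lambda,\alpha_i^\vee\rangle}$. So any $f$ on the right side of (10) equals $D_{\xi,v_{w_0\lambda}}$ for some $\xi$ and some sufficiently large $\lambda\in\Gamma^+$. For such $\lambda$ we have $w_0\lambda=w\lambda$.

Write $s_\lambda=\sum_\mu s_{\lambda,\mu}$ as a sum of weight vectors. Then

$$c_{\xi,s_\lambda}|_B=\sum_{\mu\in\Gamma}D_{\xi,s_{\lambda,\mu}}e^\mu.\tag{11}$$

The $E_j$ with $j\in X$ kill each $s_{\lambda,\mu}$, so this element lies in $\mathcal N$. Formula (11) also gives $f_\lambda|_B=e^{w_0\lambda}$.

The kernel of restriction is stable under left translations by $U^+U^0$. If it were nonzero, it would contain a weight vector killed by all the $E_i$. By (K2) this vector would be a multiple of some $f_\lambda$, which is impossible.

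Let $L$ be the set of $n\in\mathcal N$ such that $nf_\lambda\in A$ for some $\lambda$. It is a subspace, stable under right multiplication by all $e^\gamma$, $\gamma\in\Gamma$. Write a homogeneous $f\in\mathcal A(w)$ as $D_{\xi,v_{w_0\lambda}}$, with $\xi$ a weight vector. Then (11) is $fe^{w_0\lambda}$ plus terms whose coefficients have degrees of smaller height. By induction on height, $L=\mathcal N$. The argument for left denominators is the same. ∎

**Lemma 4.2.** *No prime ideal of $A$ contains any $f_\lambda$.*

**Proof.** First let $t=1$, and suppose a Poisson prime contains $f_\lambda$. Let $Y$ be its zero set. Since $B$ is a Poisson subgroup and $f_\lambda$ is $B$-semi-invariant, $\overline{BY}$ is a proper $B$-stable Poisson subvariety.

Take a nonzero conormal vector to $\overline{BY}$ at a smooth point $gK$, and regard it as an element $\zeta\in\mathfrak g$. It is orthogonal to $\mathfrak b$ and to $\operatorname{Ad}_g\mathfrak k$. The first condition says that $\zeta\in[\mathfrak b,\mathfrak b]$, so its contraction with $r$ is a nonzero multiple of $\zeta$. Since the subvariety is Poisson, this contraction lies in $\operatorname{Ad}_g\mathfrak k$. This contradicts the nondegeneracy of the invariant form on $\mathfrak k$.

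Now let $t\ne1$. Write $\mathcal O=\mathcal O_q(G)$, $V=V(\lambda)$, $s=s_\lambda$ and $\xi=\xi_{w_0\lambda}$. Of the two braidings $\sigma:V\otimes V'\to V'\otimes V$, choose the one whose $R$-matrix acts on $V$ through $U^+$ and on $V'$ through $U^-$, apart from its diagonal factor. Define

$$l:\mathcal O\to\operatorname{End}V,\qquad l(c_{\eta,v'})v=(\eta\otimes1)\,\sigma(v\otimes v').$$

By the hexagon identity $l$ is an antihomomorphism, and it factors through $\mathcal O_q(B^-)$. The standard form of the $R$-matrix shows that $l$ sends homogeneous elements to homogeneous operators, and that $l(e^\gamma)$ acts on the weight $\mu$ by $q^{\pm(\gamma,\mu)}$. It also shows that $l$ sends the function dual to $F_i$ to the product of $E_i$ with an invertible diagonal operator.

We claim that $M=l(A)s$ equals $V$. Apply Lemma 4.1 to $B^-$, using the highest components in (K3), and call the resulting localization $\mathcal N^-$. Since $M$ is finite dimensional, it is stable under the inverses of the denominators. Hence $M=l(\mathcal N^-)s$.

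The operators $l(e^\gamma)$, $\gamma\in\Gamma$, separate the weights of $s$. So $M$ is graded by weight and contains $v_{w_0\lambda}$. For $i\notin X$, the function dual to $F_i$ belongs to $\mathcal N^-$, so $E_iM\subset M$. Moreover $M$ is spanned by the second tensor factors of the vectors $\sigma(s\otimes s_\mu)$. These vectors are invariant under the Hopf subalgebra belonging to $X$, so $E_jM\subset M$ for $j\in X$ as well. The claim follows.

Let $v'_j$ be a weight basis of $V(\mu)$, with dual basis $\eta_j$. Since $\xi$ vanishes on every $E_iV$, we have $(\xi\otimes\eta_k)\sigma^{-1}\sim\eta_k\otimes\xi$. Therefore

$$f_\lambda\,c_{\eta_k,s_\mu}\ \sim\ \sum_jc_{\eta_k,v'_j}\;c_{\xi,\ l(c_{\eta_j,s_\mu})s}.$$

The matrix $(c_{\eta_k,v'_j})$ is invertible over $\mathcal O$. By the claim, the left ideal $\mathcal Of_\lambda A$ therefore contains $c_{\xi,v}$ for every $v\in V$. The identity $\sum S^{-1}(c_{(2)})c_{(1)}=\epsilon(c)$, applied to $c=c_{\xi,v_{w_0\lambda}}$, now gives

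$$1=\sum_k g_kf_\lambda a_k,\qquad g_k\in\mathcal O,\ a_k\in A.$$

By (K1) there is a unique $\mathcal K$-linear projection $\Pi:\mathcal O\to A$. Right multiplication by an element of $A$ is $\mathcal K$-linear, since $\Delta\mathcal K\subset U\otimes\mathcal K$, so it commutes with $\Pi$. Thus $1=\sum\Pi(g_k)f_\lambda a_k$ lies in $Af_\lambda A$. ∎

**Theorem 4.1.** *Let $q$ not be a root of unity, and let $\mathcal K$ be a quantization of $K$. One may take Letzter's subalgebra whenever $q$ is transcendental.*

1. *There is a $T$-equivariant homeomorphism from the space of Poisson primes of $\mathcal O(G/K)$ onto $\operatorname{Spec}\mathcal O_q(G/K)$.*
2. *It restricts to a homeomorphism from the space of symplectic leaves of $G/K$ onto $\operatorname{Prim}\mathcal O_q(G/K)$.*
3. *The $T$-stable primes, and also the $T$-orbits of primitive ideals, are indexed by the Bruhat interval $\{y\le w_Xw_0\}$.*

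**Proof.** Filter $A$ by the height of the highest weight. The associated graded algebra is $\bigoplus_{\lambda\in\Gamma^+}V(\lambda)^*$. This is the part of the noetherian $P$-graded algebra $R$ [J, §9.1; BG1, I.8] supported on the subgroup $\Gamma$. So it is noetherian, and so is $A$.

For an Ore localization of a noetherian ring, contraction is a homeomorphism onto the set of primes which miss the denominators [GW, Ch. 10]. Lemmas 4.1 and 4.2 therefore give $\operatorname{Spec}A\cong\operatorname{Spec}\mathcal N_q$, and likewise for the Poisson primes at $t=1$. These maps are equivariant, so Theorem 3.1 proves (1).

By Proposition 3.1, $A$ has finitely many $T$-stable primes. The theorem of Goodearl and Letzter then identifies its primitive ideals with those of $\mathcal N_q$. This gives (3).

The vanishing ideal of a leaf of $G/K$ is a Poisson prime. By Lemma 4.2, every leaf therefore meets the Zariski open set with coordinate ring $\mathcal N_1$. The intersection is the complement of a proper analytic subset of the leaf, so it is connected and dense. Thus the leaves of $G/K$ correspond to those of the open set. By Proposition 3.1 they correspond bijectively, through their vanishing ideals, to the primitive ideals of $A$.

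Finally, a Zariski closed subset is a union of leaves exactly when its vanishing ideal is Poisson. Hence the quotient topology on the leaves agrees with the topology induced from the Poisson primes. This proves (2). ∎

Applying the theorem to Example 4.1 proves the Hodges–Levasseur conjecture.

**Corollary 4.1.** *Let $G$ be a simply connected complex semisimple group, and let $q\in\mathbb C^\times$ not be a root of unity. There is a $T\times T$-equivariant homeomorphism from the space of symplectic leaves of $G$ onto $\operatorname{Prim}\mathcal O_q(G)$. It extends to a homeomorphism from the Poisson primes of $\mathcal O(G)$ onto $\operatorname{Spec}\mathcal O_q(G)$. In particular, $\operatorname{Prim}\mathcal O_q(G)$ is a topological quotient of $G$, and both spectra are independent of $q$.*

## § Appendix. Square roots of the minors

We prove Proposition 2.1 by induction on $\ell(w)$. The case $w=1$ is trivial. Choose $i$ with $s_iw<w$, and use $\partial,x,\mathcal A'$ as in §1. Fix a specialization and a log-central element $u\in\bar{\mathcal A}=\mathcal A(w)/J_y$.

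The subalgebra $\bar{\mathcal A}'=\mathcal A'/(J_y\cap\mathcal A')$ is spanned by part of $\bar{\mathbf B}$, and it is a domain. By (C3) and Theorem 2.1 it is isomorphic, together with its basis, to some $\mathcal A(s_iw)/J_{y'}$. So the proposition holds in $\bar{\mathcal A}'$ by induction.

**Case 1: $s_iy<y$.** Here $y\lambda-\alpha_i$ is not a weight of $V(\lambda)$, so every $d_{y,\lambda}$ lies in $\bar{\mathcal A}'$.

The functional $\xi=\xi_{y\rho}\circ F_i$ lies in $I^y$ for reasons of weight, and $\xi\circ E_i\sim\xi_{y\rho}$. Thus $J_y$ contains an element $g$ with $\partial g\sim d_{y,\rho}$. This means that $xd_{y,\rho}\in\bar{\mathcal A}'$. Consequently every element of $\bar{\mathcal A}$ is carried into $\bar{\mathcal A}'$ by multiplication by a suitable minor. For basis elements this is a statement about subsets of $\bar{\mathbf B}$, so generically also

$$\mathcal A_y=\bar{\mathcal A}'[d_{y,\lambda}^{-1}:\lambda\in P^+].\tag{A.1}$$

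Choose a minor $d$ with $du\in\bar{\mathcal A}'$. By induction $du\sim m'$, with $m'$ frozen in $\bar{\mathcal A}'$. Given $b\in\bar{\mathbf B}$, choose a minor $d'$ with $d'b\in\bar{\mathcal A}'$. Then $d'm'b\in t^{\mathbb Z}\bar{\mathbf B}$. By cancellation, $m'$ is frozen in $\bar{\mathcal A}$, and $u$ is a multiple of a frozen element.

**Case 2: $y^+=s_iy>y$.** We have $y^+\le w$. The argument has three steps.

*Step 1. The structure of $\bar{\mathcal A}$.* Since $E_iv_{y\lambda}=0$, the space $U^-v_{y\lambda}$ is stable under $E_i$. Hence $J_y$ is stable under $\partial$, and

$$\bar{\mathcal A}=\bigoplus_{n\ge0}x^n\bar{\mathcal A}'.$$

The inclusion $J_y\cap\mathcal A'\subset J_{y^+}\cap\mathcal A'$ is an equality. Indeed, both ideals are spanned by basis elements, so we may check this at $t=1$. There both quotients are domains of dimension $\ell(w)-\ell(y)-1$, by the last formula and by (A.1) for $y^+$.

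Thus $\mathcal A_{y^+}$ is a localization of $\bar{\mathcal A}'$, and $\bar{\mathcal A}$ lies in the Ore extension

$$\mathcal C=\bigoplus_{n\ge0}x^n\mathcal A_{y^+}.$$

Both $*$ and relation (4) extend to $\mathcal C$. The elements $[x^nb]$, $b\in\mathbf B_{y^+}$, are $*$-invariant modulo lower powers of $x$. The usual triangular recursion therefore gives a unique $*$-invariant basis $\mathbf B_{\mathcal C}$ of the form (5). By uniqueness and (C3), it contains $\bar{\mathbf B}$.

For dominant $\lambda$, the minor $d_{y,\lambda}$ has degree $n(\lambda)=\langle y\lambda,\alpha_i^\vee\rangle$ in $x$, and $\partial^{n(\lambda)}d_{y,\lambda}\sim d_{y^+,\lambda}$. If $n(\lambda)=n(\mu)$, then (8) gives

$$\xi_{y\lambda}\xi_{y^+\mu}\equiv\xi_{y\mu}\xi_{y^+\lambda}\pmod{I^y},$$

because both sides define the functional on $U^-$ dual to $F_i^{(n(\lambda))}$. Applying (6), we obtain, in the generic skew field of fractions,

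$$d_{y,\lambda_0}\in t^{\mathbb Z}d_{y^+,\lambda_0}\qquad\text{for all }\lambda_0\in P\text{ with }n(\lambda_0)=0.\tag{A.2}$$

*Step 2. Reduction to degree zero in $x$.* Degree in $x$ is additive, and $n:P\to\mathbb Z$ is onto. So there are dominant $\lambda_1,\lambda_2$ such that

$$u_0=u\,d_{y,\lambda_2}\,d_{y,\lambda_1}^{-1}$$

has degree zero in $x$. This element is log-central, say with exponent $\nu$. By (9), $u_0^2\sim d_{y,\lambda_0}$, where necessarily $n(\lambda_0)=0$.

Extend $\partial$ to fractions. By (A.2), $\partial(u_0^2)=0$. By (3) and log-centrality, this says that $(q^a+q^{a'})\,u_0\,\partial u_0=0$ for some integers $a,a'$. The scalar is nonzero in every specialization, so $\partial u_0=0$.

Applying $\partial^{n(\lambda_1)}$ to $d_{y,\lambda_1}u_0\in\bar{\mathcal A}$ now shows that $d_{y^+,\lambda_1}u_0\in\bar{\mathcal A}'$. This element is log-central in $\bar{\mathcal A}'$, so by induction it is a multiple of a frozen element. Hence $u_0\sim m$ for some $m\in\mathbf B_{y^+}$ which satisfies (7) on $\mathbf B_{y^+}$.

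*Step 3. Multiplication by $m$ on $\mathbf B_{\mathcal C}$.* The basis elements $m^2$ and $d_{y^+,\lambda_0}$ are proportional in our specialization, so they are equal generically. By (A.2) and Lemma 2.1,

$$m^2f=q^{2(\nu,|f|)}fm^2\quad\text{for all homogeneous $f$ in the generic algebra }\mathcal C.\tag{A.3}$$

For $b\in\mathbf B_{y^+}$ this determines the exponent in (7): $mb=t^{(\nu,|b|)}m\odot b$. For $f=x$, comparison with (4) gives $(\nu,\alpha_i)=(|m|,\alpha_i)$. Call this number $c$.

The element $g=mx-q^cxm$ lies in $\mathcal A_{y^+}$, and (A.3) gives $mg+q^cgm=0$. By (7), the operator $g\mapsto mg+q^cgm$ sends each $b\in\mathbf B_{y^+}$ to a nonzero multiple of $m\odot b$, so it is injective. Hence $g=0$, and $m$ is log-central with exponent $\nu$ in the generic algebra $\mathcal C$.

It follows that the operator $f\mapsto t^{-(\nu,|f|)}mf$ commutes with $*$ and sends $[x^nb]$ to $[x^n(m\odot b)]$. By the uniqueness in (5), it maps $\mathbf B_{\mathcal C}$ into itself.

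For $b\in\bar{\mathbf B}$ we conclude that $m\,d_{y,\lambda_1}b\in t^{\mathbb Z}\mathbf B_{\mathcal C}$. In our specialization this element is proportional to $u\,d_{y,\lambda_2}b$, which lies in the span of $\bar{\mathbf B}$. So it belongs to $t^{\mathbb Z}\bar{\mathbf B}$. Therefore $u\,d_{y,\lambda_2}$ is a multiple of a frozen element, and by cancellation so is $u$. ∎
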